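\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\ii}{{\rm i}}
\newcommand{\e}{\varepsilon}
\newcommand{\HH}{\mathcal H}
\newcommand{\LL}{\mathcal L}
\newcommand{\UU}{\mathcal U}
\newcommand{\EE}{\mathcal E}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Meas}{Meas}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\DC}{DC}

\begin{document}

\title[Harmonic oscillator with a bounded potential]
{1d Quantum Harmonic Oscillator Perturbed by an Arbitrary Bounded Potential}
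\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The oscillator $-\partial_x^2+x^2$, forced by a small time quasi-periodic potential which is only bounded and measurable in $x$, is shown to be reducible for most frequencies. The reducing transformation is unitary and strongly continuous, and the Floquet spectrum is pure point. This answers a question of Eliasson. We also find the decay rate at which the stronger conclusion of KAM theory breaks down. With $n$ frequencies, decay like $(\ln\ln|x|)^{-\beta}$, $\beta>n$, gives an analytic transformation close to the identity. For $\beta=n$ there is a smooth potential for which, at almost every frequency, no reducing transformation is norm continuous.
\end{abstract}

\maketitle

\section{Introduction and Main Results}

\subsection{Statement of the Results}
The subject of this paper is the equation
\begin{equation}\label{main}
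\ii\partial_tu=Tu+\e V(x,\theta+\omega t;\omega)u,\qquad T=-\partial_x^2+x^2,\quad x\in\R.
\end{equation}
Here $V$ is real, $\e>0$, $\theta\in\T^n=\R^n/2\pi\Z^n$ and $\omega\in\Pi=[0,2\pi)^n$. Let $h_j$, $j\ge0$, be the normalized Hermite functions, so that $Th_j=(2j+1)h_j$, and let $\HH^p=D(T^{p/2})$. Write $\UU(t;\theta)$ for the propagator of \eqref{main} from time $0$ to time $t$. A family of invertible operators $U(\theta)$ on $L^2(\R)$ \emph{reduces} \eqref{main} to the autonomous equation $\ii\partial_tv=H_\infty v$ if
\begin{equation}\label{red}
\UU(t;\theta)=U(\theta+\omega t)e^{-\ii tH_\infty}U(\theta)^{-1}\qquad\text{for all }t\in\R,\ \theta\in\T^n.
\end{equation}

Wang and Liang \cite{WL} proved reducibility for most $\omega$ when $V$ is analytic in $\theta$, has two bounded $x$-derivatives and decays like $(\ln|x|)^{-4(n+2)}$. Our first theorem needs neither decay nor regularity in $x$. We assume that $V$ is measurable in $x$, of class $C^{r_0}$ in $\theta$, and that for some $M$
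\begin{equation}\label{V1}
|\partial_\theta^\alpha V|\le M\quad(|\alpha|_1\le r_0),\qquad
|V(x,\theta;\omega)-V(x,\theta;\omega')|\le M|\omega-\omega'|.
\end{equation}

\begin{Theorem}\label{T1}
There is an integer $r_0=r_0(n)$ with the following property. If \eqref{V1} holds, there are sets $\Pi_\e\subset\Pi$ with $\Meas(\Pi\setminus\Pi_\e)\to0$ as $\e\to0$ such that, for $\omega\in\Pi_\e$, a unitary family $U(\theta)$ reduces \eqref{main} to an operator
\[
H_\infty h_j=\lambda_jh_j,\qquad \lambda_j\in\R,\quad \lambda_j/j\to2.
\]
For $0\le p\le2$, the operators $U(\theta)^{\pm1}$ are uniformly bounded on $\HH^p$ and strongly continuous in $\theta$. Each map $\theta\mapsto U(\theta)h_j\in L^2$ is $C^1$.
\end{Theorem}

\begin{Corollary}\label{C1}
Assume \eqref{V1} and let $\omega\in\Pi_\e$. The Floquet operator
\[
K=-\ii\omega\cdot\partial_\theta+T+\e V(x,\theta;\omega)\quad\text{on }L^2(\R)\otimes L^2(\T^n)
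\]
has pure point spectrum. If $0\le p\le2$ and $u(0)\in\HH^p$, the solution of \eqref{main} is almost periodic in $\HH^p$, and $\sup_t\|u(t)\|_{\HH^p}\le C_{\omega,\e}\|u(0)\|_{\HH^p}$.
\end{Corollary}

When KAM theory applies it gives more, namely a transformation which is analytic and close to the identity in operator norm. The next two theorems show how far that conclusion extends. Put
\[
\la x\ra=1+|x|,\qquad \LL(x)=\ln\ln(16+|x|),\qquad \T^n_\rho=\{\theta:|\Im\theta|<\rho\}.
\]

\begin{Theorem}\label{T2}
Let $V$ be measurable in $x$ and analytic in $\theta\in\T^n_\rho$, and let it be bounded and uniformly Lipschitz in $\omega$ on $\R\times\T_\rho^n\times\Pi$. Suppose that for some $\beta>n$ and all real $x,\theta$,
\begin{equation}\label{V2}
|V(x+y,\theta;\omega)-V(x,\theta;\omega)|\le M\LL(x)^{-\beta}\qquad\text{if }|y|\le\la x\ra^{-1}.
\end{equation}
Then, for small $\e$, the conclusion of Theorem \ref{T1} holds with $U$ analytic on $\T^n_{\rho/2}$, and for $0\le p\le 2$
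\begin{equation}\label{close}
\begin{gathered}
\Meas(\Pi\setminus\Pi_\e)\le C\e^{1/20},\qquad |\lambda_j-2j-1|\le C\e,\\
\|U(\theta)^{\pm1}-{\rm Id}\|_{\HH^p\to\HH^p}\le C\e^{3/4}.
\end{gathered}
\end{equation}
\end{Theorem}

Condition \eqref{V2} holds if $|V|\le C\LL(x)^{-\beta}$. It also holds, with no decay of $V$, if $|\partial_xV|\le C\la x\ra\LL(x)^{-\beta}$. In both cases the range $\beta>n$ is optimal.

\begin{Theorem}\label{T3}
For all $n\ge1$ and $\rho>0$ there is a real potential $V(x,\theta)$, smooth in $x$ and analytic in $\theta\in\T^n_\rho$, such that
\begin{equation}\label{V3}
|\partial_x^\nu V(x,\theta)|\le C_\nu\la x\ra^\nu\LL(x)^{-n}\quad\text{on }\R\times\T^n_\rho,\qquad\nu\ge0,
\end{equation}
and, for almost every $\omega\in\Pi$ and every $\e>0$,
\begin{equation}\label{noneq}
\limsup_{\theta\to0}\ \sup_t\|\UU(t;\theta)-\UU(t;0)\|=2.
\end{equation}
For these $\omega$ and $\e$, no norm continuous family $U$ satisfies \eqref{red}, whatever $H_\infty$ is.
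\end{Theorem}

Thus strong continuity cannot be replaced by norm continuity in Theorem \ref{T1}, even for smooth potentials tending to zero.

\subsection{Related results}
For oscillators whose eigenvalue gaps grow, reducibility was proved by Bambusi and Graffi \cite{BG} and by Liu and Yuan \cite{LY}, even for some unbounded perturbations. The gaps of $T$ are constant, and the first results for it required decay of $V$. The decay was Gaussian in the work of W.-M. Wang \cite{W}, polynomial in that of Gr\'ebert and Thomann \cite{GT}, and logarithmic in \cite{WL}. In 2011 Eliasson asked whether boundedness is enough when $V$ is smooth in $x$ and analytic in $\theta$; the question is recorded in \cite{WL,LW,HW}.

Later work replaced decay by conditions on derivatives. Bambusi \cite{Ba} treated perturbations in symbol classes, which may be unbounded. For bounded $V$, Liang and Z.-Q. Wang \cite{LW} assumed $|x\partial_xV|\le C$. The closest result that we know is due to Haus and Z.-Q. Wang \cite{HW}, who assume $|\partial_xV|\le C\la x\ra^\delta$ with $\delta<1$. They list Eliasson's question as open, and suggest that $|\partial_xV|\le C\la x\ra\ln^{-\delta'}(2+|x|)$ should suffice for some $\delta'(n)$. Theorem \ref{T2} covers these potentials and those of \cite{WL,LW}. Theorem \ref{T3} shows that the theorem of \cite{HW} fails for $\delta=1$. By Theorems \ref{T1} and \ref{T3}, the answer to Eliasson's question is yes for strongly continuous transformations and no for norm continuous ones.

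\subsection{The main idea for proving the theorems}
As in \cite{LW,HW}, we study the differences $W_{i+1,j+1}-W_{ij}$ of the Hermite matrix of a potential $W$. This point of view goes back to \cite{Ch,FG} and is related to the T\"oplitz--Lipschitz property of \cite{EK}. For $W\in L^\infty$ the differences need not tend to zero. Our starting observation is that, along each diagonal, their $\ell^2$ norm over a dyadic block of indices stays bounded. So the matrix is nearly T\"oplitz except at a few places in each block.

These few places can violate the second Melnikov conditions for almost every $\omega$, and this is how Theorem \ref{T3} is proved. But they are too few to support a long chain of resonances. For Theorem \ref{T1} we therefore give up the Melnikov conditions and use a multiscale analysis of $K$ in the Fourier variable. The method comes from Fr\"ohlich and Spencer \cite{FS}. Its combination with bounds on chains of resonant sites is due to Bourgain \cite{Bo}, and we use polynomial estimates as Berti and Bolle do \cite{BB}. Elimination of double resonances was applied to Floquet operators in \cite{BW,W}, and the link between point spectrum and reducibility is discussed in \cite{JL}.

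Theorem \ref{T2} uses the usual KAM iteration \cite{BG}, in the operator norms of \cite{HW}. No T\"oplitz structure is carried through the iteration: we recover it for the eigenvalues from a commutator identity. The measure estimate then counts dyadic blocks instead of single indices, which accounts for the second logarithm.

\medskip
\noindent{\it Plan of the proof.} Sect.~\ref{S2} states two abstract theorems. Sect.~\ref{S3} contains the estimates on Hermite functions, and Sect.~\ref{S4} derives the results above. The abstract theorems are proved in Sect.~\ref{S5}, apart from their measure estimates, which are in Sect.~\ref{S6}. Two standard facts are recalled in the Appendix.

\medskip
\noindent{\it Notations.} For vectors, $|\cdot|$ is the maximum norm and $|\cdot|_1$ the $\ell^1$ norm. We write $\|\cdot\|$ for $L^2$ and operator norms, $(\cdot,\cdot)$ for the scalar product, and $W_{ij}=(Wh_j,h_i)$. Entries with a negative index are zero. The torus carries normalized measure. The relation $X\preceq Y$ means $X\le CY$ with $C$ depending only on fixed data such as $n,M,\rho,\beta$, and $X\asymp Y$ means $X\preceq Y\preceq X$. For $\tau>n$ let
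\[
\DC(\gamma,\tau)=\{\omega\in\Pi:\ \dist(k\cdot\omega,2\Z)\ge\gamma|k|^{-\tau}\text{ for all }k\in\Z^n\setminus\{0\}\}.
\]
Then $\Meas(\Pi\setminus\DC(\gamma,\tau))\preceq\gamma$.

\section{Reducibility Theorems}\label{S2}

Define an isometry $S$ and weights $w_m$, $m\in\Z$, by
\[
Sh_j=h_{j+1},\qquad w_mh_j=\la j-m\ra h_j.
\]
Note that $TS=S(T+2)$ and $w_{m+1}S=Sw_m$. For a bounded operator $W$ put
\[
\Delta_{m,d}(W)=\|w_{m+d}^{-1}[W,S^d]w_m^{-1}\|,\qquad\Delta_m(W)=\Delta_{m,1}(W).
\]
These seminorms measure how far $W$ is from a T\"oplitz matrix near the index $m$. From $[W,S^d]=\sum_{l<d}S^{d-1-l}[W,S]S^l$, and from the Hilbert--Schmidt bound, we get
\begin{gather}
\Delta_{m,d}(W)\le\sum_{l=0}^{d-1}\Delta_{m+l}(W),\label{tele}\\
\Delta_{m,d}(W)^2\le\sum_{i\ge-d,\ j\ge0}\frac{|W_{i+d,j+d}-W_{ij}|^2}{\la i-m\ra^2\la j-m\ra^2}.\label{HS}
\end{gather}

Now replace $V$, in \eqref{main} and in $K$, by a family $P(\theta;\omega)=\sum_k\hat P(k;\omega)e^{\ii k\cdot\theta}$ of bounded self-adjoint operators. Set $\Delta_{m,d}=\sup_{\theta,\omega}\Delta_{m,d}(P(\theta;\omega))$, the supremum being over $\T^n\times\Pi$, and $\Delta_m=\Delta_{m,1}$. We fix the following exponents, which are not optimized:
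\begin{equation}\label{exps}
\begin{gathered}
\kappa=(2n+2)(n+3)^2+3n+2,\qquad a=(n+1)(\kappa+2),\\
b=(2\kappa+4)(a+n),\qquad r=2(2a+b+n).
\end{gathered}
\end{equation}

\smallskip
\noindent{\bf Assumption $\mathcal A$} (Regularity). $\sum_k\la k\ra^r\|\hat P(k;\omega)\|\le1$ and $\|P(\theta;\omega)-P(\theta;\omega')\|\le|\omega-\omega'|$.

\smallskip
\noindent{\bf Assumption $\mathcal B$} (Sparse defects). For every finite interval $I\subset\Z$ and $0<\eta\le1$,
\[
\#\{m\in I:\Delta_m>\eta\}\preceq\eta^{-2n-2}\ln(2+\#I).
\]

\noindent{\bf Assumption $\mathcal C$} (Decaying defects). For some $\beta>n$ one has $\Delta_{m,d}\preceq\LL(m)^{-\beta}$ whenever $m\ge3$ and $1\le d\le\ln m$.

\begin{Theorem}\label{A1}
Under Assumptions $\mathcal A$ and $\mathcal B$, for each $\gamma\in(0,1)$ there is $\e_*(\gamma)>0$ with the following property. If $\e<\e_*(\gamma)$, then for almost every $\omega\in\DC(\gamma,n+1)$ there exist $U$ and $H_\infty$ as in Theorem \ref{T1}.
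\end{Theorem}

\begin{Theorem}\label{A2}
Let $P$ be analytic in $\theta$, bounded and uniformly Lipschitz in $\omega$ on $\T^n_\rho\times\Pi$. Under Assumptions $\mathcal B$ and $\mathcal C$, the conclusion of Theorem \ref{T2} holds.
\end{Theorem}

\section{Estimates on eigenfunctions}\label{S3}

In this section $W\in L^\infty(\R)$ acts by multiplication, and $\|W\|_\infty\le1$.

\subsection{A square sum estimate}

\begin{lemma}\label{bessel}
Let $q\in\Z$, $J\ge1$ and $f=\sum_jc_jh_{j+q}h_j$, where the sum is over $0\le j,\,j+q\le4J$. Then $\|f'\|_{L^1}\preceq J^{1/2}\|c\|_{\ell^2}$, uniformly in $q$.
\end{lemma}

\begin{proof}
After relabelling we may take $q\ge0$. We use the classical formula \cite[\S1.9]{Fo}
\[
\int_\R e^{-\ii x\xi}h_{j+q}h_j\,dx=\sqrt{\frac{j!}{(j+q)!}}\Big(\frac{-\ii\xi}{\sqrt2}\Big)^qe^{-\xi^2/4}L_j^{(q)}(\xi^2/2).
\]
The Laguerre polynomials $L_j^{(q)}$ are orthogonal for $t^qe^{-t}dt$, with squared norms $(j+q)!/j!$. The substitution $t=\xi^2/2$ therefore gives
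\[
\int_\R|\xi||\hat f(\xi)|^2d\xi=2\|c\|^2.
\]
Next, $f'$ is $e^{-x^2}$ times a polynomial of degree at most $8J+1$. It thus lies in the span of the first $8J+2$ eigenfunctions of $-\partial_x^2+4x^2$, so that
\[
\|f''\|^2+4\|xf'\|^2\preceq J\|f'\|^2.
\]
By H\"older's inequality in $\xi$,
\[
\|f'\|^2\preceq\|c\|^{4/3}\|f''\|^{2/3}\preceq J^{1/3}\|c\|^{4/3}\|f'\|^{2/3},
\]
that is, $\|f'\|\preceq J^{1/4}\|c\|$. Finally $\|f'\|_{L^1}\preceq\|f'\|^{1/2}\|xf'\|^{1/2}\preceq J^{1/4}\|f'\|$.
\end{proof}

\begin{lemma}\label{square}
For every finite interval $I\subset\Z$ we have $\sum_{m\in I}\Delta_m(W)^2\preceq\ln(2+\#I)$.
\end{lemma}

\begin{proof}
The relations $(x+\partial_x)h_{i+1}=\sqrt{2i+2}\,h_i$ and $(x-\partial_x)h_j=\sqrt{2j+2}\,h_{j+1}$ give
\[
(h_{i+1}h_j)'=\sqrt{2i+2}\,h_ih_j-\sqrt{2j+2}\,h_{i+1}h_{j+1}.
\]
For $i\ge-1$ and $j\ge0$ write $W_{i+1,j+1}-W_{ij}=X_{ij}+Y_{ij}$, where
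\[
Y_{ij}=-\frac1{\sqrt{2j+2}}\int_\R W\,(h_{i+1}h_j)'dx\quad\text{if }|i-j|\le j,
\]
and $Y_{ij}=0$ otherwise. In the first case $X_{ij}=(\sqrt{(i+1)/(j+1)}-1)W_{ij}$. Hence in both cases
\[
|X_{ij}|\le\frac{\la i-j\ra}{j+1}\big(|W_{ij}|+|W_{i+1,j+1}|\big).
\]
We insert this decomposition into \eqref{HS} and use
\[
\la i-m\ra^{-2}\la j-m\ra^{-2}\preceq\la i-j\ra^{-2}\big(\la i-m\ra^{-2}+\la j-m\ra^{-2}\big).
\]
Since $\sum_i|W_{ij}|^2\le1$, the contribution of $X$, summed over all $m\in\Z$, is $\preceq\sum_j(j+1)^{-2}\preceq1$. The contribution of $Y$, summed over $m\in I$, is
\[
\preceq\sup_{d,t\in\Z}\ \sum_{j\in I+t}|Y_{j+d,j}|^2.
\]
Lemma \ref{bessel} with $q=d+1$ and duality give $\sum_{J\le j+1<2J}|Y_{j+d,j}|^2\preceq1$ for all $J\ge1$ and $d$. It remains to note that $I+t$ meets $O(\ln(2+\#I))$ dyadic blocks.
\end{proof}

\subsection{Matrix elements near the diagonal}
Given a large integer $J$, put $N=2J+1$. For $|x|<\sqrt N$ define $\phi\in(0,\pi)$ and $\Phi$ by
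\begin{equation}\label{phase}
x=\sqrt N\cos\phi,\qquad\Phi=\frac N4(2\phi-\sin2\phi)-\frac\pi4.
\end{equation}
Then $\partial_\phi\Phi=N\sin^2\phi$. We use the uniform Plancherel--Rotach formula (see \cite{Mu} and \cite[\S1.5]{Th}): for $|x|\le N^{1/2}-N^{-1/6}$,
\begin{equation}\label{PR}
h_J(x)=\sqrt{2/\pi}\,(N-x^2)^{-1/4}\cos\Phi+O\big(N^{1/2}(N-x^2)^{-7/4}\big).
\end{equation}
It is usually stated for $x\ge0$, and extends to $x<0$ by parity.

\begin{lemma}\label{wkb}
For $|i|,|j|\le J^{1/10}$, the entry $W_{J+i,J+j}$ equals
\[
\frac1\pi\int_0^\pi W(\sqrt N\cos\phi)\big[\cos((i-j)\phi)+\cos(2\Phi+(i+j)\phi)\big]d\phi+O(J^{-1/10}).
\]
\end{lemma}

\begin{proof}
Let $\delta=J^{-1/10}$ and $\Omega=\{x:\delta\le\phi\le\pi-\delta\}$. On $\Omega$ we have $J^{4/5}\preceq N-x^2$. At fixed $x$,
\[
\partial_N\Phi=\phi/2,\qquad\partial_N^2\Phi=\frac x{4N\sqrt{N-x^2}}=O(J^{-9/10}).
\]
So \eqref{PR} for the index $J+i$ and Taylor's formula give, on $\Omega$,
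\[
h_{J+i}(x)=\sqrt{2/\pi}\,(N-x^2)^{-1/4}\big[\cos(\Phi+i\phi)+O(J^{-7/10})\big].
\]
As $|dx|=\sqrt{N-x^2}\,d\phi$, the asserted formula holds for $\int_\Omega Wh_{J+i}h_{J+j}$. Take $W=1$ and $i=j$. On $[\delta,\pi-\delta]$ the derivative of $2\Phi+2i\phi$ is piecewise monotone and at least $cJ^{4/5}$, so the oscillating term contributes $O(\delta)$. Hence $\int_{\R\setminus\Omega}h_{J+i}^2=O(\delta)$. The Cauchy--Schwarz inequality now bounds $\int_{\R\setminus\Omega}Wh_{J+i}h_{J+j}$.
\end{proof}

\begin{lemma}\label{modulus}
Suppose that $|W(x+y)-W(x)|\le M\LL(x)^{-\beta}$ for $|y|\le\la x\ra^{-1}$, and let $0<\beta'<\beta$. Then $\Delta_{J,d}(W)\preceq\LL(J)^{-\beta'}$ for $1\le d\le\ln J$.
\end{lemma}

\begin{proof}
We may take $J$ large. Put $\eta=\LL(J)^{-\beta}$, $\delta=J^{-1/10}$ and $\Theta=2\Phi+q\phi$, where $|q|\le2J^{1/10}$. Consider the two intervals on which $\sin\phi\ge\delta$ and $|\cos\phi|\ge\delta$. There
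\[
\Theta'\asymp N\sin^2\phi,\qquad|\Theta''/\Theta'|\preceq\delta^{-1},\qquad\LL(x)\asymp\LL(J).
\]
Cut these intervals into arcs on which $\Theta$ increases by $2\pi$. The arcs have length $O(J^{-4/5})$, and they cover $(0,\pi)$ up to a set of measure $O(\delta)$.

On each arc $\Theta'$ is constant up to a relative error $O(J^{-7/10})$, so the mean of $\cos\Theta$ is $O(J^{-7/10})$. The corresponding $x$-interval has length $O(N^{-1/2}/\sin\phi)$. It can be crossed in $O(1/\sin\phi)$ steps of length $\la\sqrt N\ra^{-1}$, so $W$ varies on it by $O(\min\{1,\eta/\sin\phi\})$. Summing over the arcs, we get
\[
\Big|\int_0^\pi W(\sqrt N\cos\phi)\cos\Theta\,d\phi\Big|\preceq\delta+\eta\ln(1/\eta)\preceq\LL(J)^{-\beta'}.
\]
The first term in Lemma \ref{wkb} depends only on $i-j$. Thus $|W_{i+d,j+d}-W_{ij}|\preceq\LL(J)^{-\beta'}$ if $|i-J|,|j-J|\le\frac12J^{1/10}$. The other terms in \eqref{HS} add up to $O(\delta)$.
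\end{proof}

\section{Application to quantum harmonic oscillators}\label{S4}

\subsection{Proof of Theorems \ref{T1} and \ref{T2} and of Corollary \ref{C1}}
Let $P$ be multiplication by $V$, and take $r_0=r+n+1$. After dividing $V$ by a constant and rescaling $\e$, Assumption $\mathcal A$ follows from \eqref{V1}.

The map $(\theta,\omega)\mapsto V(\cdot,\theta;\omega)\in L^\infty$ is Lipschitz, so its range has an $\eta/4$-net of $O(\eta^{-2n})$ elements. Since $\Delta_m(W)\le2\|W\|$, the inequality $\Delta_m>\eta$ implies $\Delta_m(W)>\eta/2$ for some $W$ in the net. By Lemma \ref{square}, each $W$ accounts for $O(\eta^{-2}\ln(2+\#I))$ indices $m\in I$. This proves Assumption $\mathcal B$. Theorem \ref{T1} follows from Theorem \ref{A1} by letting $\gamma\to0$ slowly as $\e\to0$.

Under the hypotheses of Theorem \ref{T2}, \eqref{V1} holds by Cauchy's estimates. Lemma \ref{modulus} gives Assumption $\mathcal C$ with any exponent in $(n,\beta)$, so Theorem \ref{A2} applies.

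For the corollary, the functions $e^{\ii k\cdot\theta}U(\theta)h_j$ form an orthonormal basis of eigenvectors of $K$. The norm bound follows from \eqref{red}. If $U(\theta)^{-1}u(0)=\sum v_jh_j$, then $u(t)=\sum v_je^{-\ii\lambda_jt}U(\theta+\omega t)h_j$. This series of quasi-periodic functions converges in $\HH^p$ uniformly in $t$. \qed

\subsection{Proof of Theorem \ref{T3}}
\emph{Step 1: the potential.}
Put $g(k)=e^{-(1+n\rho)|k|}$. List all triples $(k,d,s)$ with
\[
k\in\Z^n\setminus\{0\},\qquad d\in\Z\cap[1,4n|k|],\qquad s\in g(k)^2\Z,\quad|s|\le|k|^{-n}
\]
as $(k_m,d_m,s_m)$, $m\ge1$, with $|k_m|$ nondecreasing. Write $g_m=g(k_m)$. Counting the triples gives
\begin{equation}\label{count}
g_m^{-1}\le m\le g_m^{-3}\qquad\text{for large }m.
\end{equation}
Fix a real $\chi\in C_c^\infty((\pi/6,\pi/3))$ with $\int\chi=\pi$. The sequence
\[
c(l)=\frac1\pi\int_0^\pi\chi(\phi)\cos(l\phi)\,d\phi
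\]
is even and rapidly decreasing, and $c(0)=1$. Let $J_m=2^{m^2}$, and let $N_m,\phi_m,\Phi_m$ be given by \eqref{phase} with $J=J_m$. Define
\begin{gather*}
W^{m,q}(x)=2\chi(\phi_m)\cos(2\Phi_m+q\phi_m),\\
V_m=s_mW^{m,0}+2g_m\cos(k_m\cdot\theta)W^{m,d_m},\qquad V=\sum_{m\ge1}V_m,
\end{gather*}
with $W^{m,q}=0$ for $|x|\ge\sqrt{N_m}$. The $V_m$ are supported in the disjoint intervals $\frac12\sqrt{N_m}<x<\frac{\sqrt3}2\sqrt{N_m}$, on which $\LL(x)\asymp|k_m|$ by \eqref{count}. Both coefficients in $V_m$ are $O(|k_m|^{-n})$ on $\T^n_\rho$, and each $x$-derivative costs a factor $O(\sqrt{N_m})$. This proves \eqref{V3}.

Write $J=J_m$ and $N=N_m$. Apply Lemma \ref{wkb} and integrate by parts in the terms that still contain $\Phi_m$. This gives
\begin{equation}\label{hankel}
W^{m,q}_{J+i,J+j}=c(i+j-q)+O(J^{-1/10}),\qquad|i|,|j|,|q|\le J^{1/10}.
\end{equation}
Inside $|x|<\sqrt N$, the function $V-V_m$ is supported where $|x|\preceq2^{-m}\sqrt N$. Lemma \ref{wkb}, applied to $(V-V_m)^2$, gives $\|(V-V_m)h_{J+i}\|^2\preceq2^{-m}$ for $|i|\le J^{1/10}$. Taking Hilbert--Schmidt norms, and noting that $d_m\preceq\ln m$, we obtain for large $m$
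\begin{equation}\label{others}
\|(V-V_m)w_{J+i}^{-1}\|\preceq2^{-m/2}=o(g_m),\qquad|i|\le2d_m.
\end{equation}

\emph{Step 2: choice of a resonance.}
The Khintchine--Groshev theorem \cite{Sp} shows that, for almost every $\omega$, the inequality $\dist(k\cdot\omega,2\Z)<|k|^{-n}/\ln|k|$ has infinitely many solutions. For fixed $d$, the set $\{\omega\in\Pi:|k\cdot\omega-2d|\le|k|^{-n}\}$ has measure $O(|k|^{-n-1})$, which is summable in $k$. Hence almost every $\omega$ admits a sequence of pairs $(k,d)$ with
\[
|k|\to\infty,\qquad d\to+\infty,\qquad\zeta:=k\cdot\omega-2d=o(|k|^{-n}).
\]
Fix such an $\omega$ and any $\e>0$, and write $g=g(k)$. All limits below are taken along this sequence. Error terms are measured in $L^2(\R)$, uniformly in real $\theta$.

Let $\Gamma=(c(i+j))_{i,j\in\Z}$, a bounded operator on $\ell^2(\Z)$. Let $\mu_i(\sigma)$ and $v_i$ be the eigenvalues and eigenvectors of $\diag(2i)+\sigma\Gamma$ given by Lemma \ref{pert}. Then
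\[
\mu_d(\sigma)-\mu_0(\sigma)=2d-\sigma(1-c(2d))+O(\sigma^2),\qquad c(2d)\to0.
\]
By the intermediate value theorem, this difference equals $k\cdot\omega$ at some $\sigma_*$ with $|\sigma_*|\le2|\zeta|$. Eventually $|\sigma_*|\le\e|k|^{-n}$ and $d\le4n|k|$. So there is $m$ with $k_m=k$, $d_m=d$ and $|\e s_m-\sigma_*|\le\e g^2$. Put $\sigma=\e s_m$.

For $i=0,d$, Lemma \ref{pert} also gives an eigenvector $u_i=h_{J+i}+o(1)$ of $T+\sigma W^{m,0}$, with eigenvalue $N+\tilde\mu_i$ and $\|w_{J+i}u_i\|\preceq1$. Embed $L^2(\R)$ in $\ell^2(\Z)$ by sending $h_{J+j}$ to the $j$-th basis vector, and extend $W^{m,0}$ by zero. Then
\[
(\tilde\mu_i-\mu_i(\sigma))(u_i,v_i)=\sigma\big((W^{m,0}-\Gamma)u_i,v_i\big)=O(J^{-1/20}).
\]
For the last bound we used the weighted estimates on $u_i,v_i$ and the fact that, by \eqref{hankel}, the matrix $\la j-i\ra^{-1}(W^{m,0}-\Gamma)_{jj'}\la j'-i\ra^{-1}$ has Hilbert--Schmidt norm $O(J^{-1/20})$. Since $(u_i,v_i)\to1$ and $g\ge1/m$,
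\begin{equation}\label{tuned}
\tilde\mu_d-\tilde\mu_0=k\cdot\omega+o(g).
\end{equation}

\emph{Step 3: oscillation between two levels.}
Set $E=N+\tilde\mu_0$. By \eqref{others} and \eqref{tuned},
\begin{equation}\label{quasi}
\begin{aligned}
(K-E)u_0&=\e g\,(e^{-\ii k\cdot\theta}+e^{\ii k\cdot\theta})W^{m,d}h_J+o(g),\\
(K-E)e^{-\ii k\cdot\theta}u_d&=\e g\,(1+e^{-2\ii k\cdot\theta})W^{m,d}h_{J+d}+o(g).
\end{aligned}
\end{equation}
The four main terms have the form $\e ge^{\ii lk\cdot\theta}F_l$, with $l=-1,1,0,-2$ and $\|F_l\|\preceq1$. By \eqref{hankel}, the component of $F_l$ along $h_{J-ld}$ is $1+o(1)$ for $l=-1,0$, and is $c(2d)+o(1)=o(1)$ for $l=1,-2$.

Let $F_l^\perp$ be the rest of $F_l$, and let $Y_l\perp h_{J-ld}$ solve $(T-N+2ld)Y_l=F_l^\perp$. Then $\|w_{J-ld}Y_l\|\preceq1$. Hence $VY_l=o(1)$, by \eqref{others} and $\|V_m\|_\infty\to0$. Since also $\zeta\to0$ and $\tilde\mu_0\to0$,
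\[
(K-E)e^{\ii lk\cdot\theta}Y_l=e^{\ii lk\cdot\theta}F_l^\perp+o(1).
\]
Subtract the corresponding terms $\e ge^{\ii lk\cdot\theta}Y_l$ from the two functions on the left of \eqref{quasi}. We obtain $\Psi_0=h_J+o(1)$ and $\Psi_1=e^{-\ii k\cdot\theta}h_{J+d}+o(1)$ such that
\[
(K-E)\Psi_0=\e g\Psi_1+o(g),\qquad(K-E)\Psi_1=\e g\Psi_0+o(g).
\]
Consequently
\[
e^{-\ii Et}\big[\cos(\e gt)\Psi_0(\theta+\omega t)-\ii\sin(\e gt)\Psi_1(\theta+\omega t)\big]
\]
solves \eqref{main} up to an error $o(g)$. At $t=\pi/(2\e g)$, Duhamel's formula gives
\[
\UU(t;\theta)h_J=-\ii e^{-\ii(E+k\cdot\omega)t}e^{-\ii k\cdot\theta}h_{J+d}+o(1).
\]
Choosing $\theta$ with $k\cdot\theta=\pi$ and $|\theta|=\pi/|k|$ proves \eqref{noneq}.

Finally, \eqref{red} implies
\[
\UU(t;\theta)=U(\theta+\omega t)U(\omega t)^{-1}\,\UU(t;0)\,U(0)U(\theta)^{-1}.
\]
If $U$ were norm continuous, the right side would tend to $\UU(t;0)$ uniformly in $t$ as $\theta\to0$. This contradicts \eqref{noneq}. \qed

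\section{Proof of the Reducibility Theorems}\label{S5}

In Sects.~\ref{chains}--\ref{end1} we assume $\mathcal A$ and $\mathcal B$, and take $\e\le1$ and $\omega\in\DC(\gamma,n+1)$. By Fourier series, $K$ acts on $\ell^2(\Z^n;L^2(\R))$ as
\[
(Ku)(k)=(k\cdot\omega+T)u(k)+\e\sum_{k'}\hat P(k-k')u(k').
\]
For $A\subset\Z^n$ let $\one_A$ be the projection onto sequences supported in $A$, and write $\one_k=\one_{\{k\}}$. Let $\Lambda_L=\{k:|k|\le L\}$, and let $K_L$ be the compression of $K$ to $\Lambda_L$. It has compact resolvent. Translation by $k$ conjugates $K$ to $K+k\cdot\omega$. We call a site $k$ \emph{$(L,E)$-resonant} if
\[
\dist(E-k\cdot\omega,\spec K_L)<L^{-a}.
\]

\subsection{Chains of resonant sites}\label{chains}

\begin{lemma}\label{shift}
Let $\ell\ge1$, $\mu\in\spec K_\ell$, $|\mu-2m|\le3$ and $d\ge0$. Then
\[
\min\{1,\dist(\mu+2d,\spec K_\ell)\}\preceq\ell^2\Delta_{m,d}.
\]
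\end{lemma}

\begin{proof}
Put $G(z)=(K_\ell-z)^{-1}$ and $z=\mu+\ii$. From $TS^d=S^d(T+2d)$ we get, with $P$ compressed to $\Lambda_\ell$,
\[
S^dG(z)-G(z+2d)S^d=\e\,G(z+2d)[P,S^d]G(z).
\]
Since $\|K_\ell-T\|\preceq\ell$, both $w_mG(z)$ and $G(z+2d)w_{m+d}$ have norm $O(\ell)$. A unit eigenvector $\psi$ for $\mu$ satisfies $G(z)\psi=\ii\psi$. Therefore
\[
\|(G(z+2d)-\ii)S^d\psi\|\preceq\ell^2\Delta_{m,d},\qquad\|S^d\psi\|=1.
\]
The spectral theorem finishes the proof, because $|(t-\ii)^{-1}-\ii|=|t|/\sqrt{1+t^2}$ for real $t$.
\end{proof}

\begin{lemma}\label{chain}
There is $\ell_0(\gamma)$ such that, for all integers $\ell\ge\ell_0$ and all $E\in\R$, every sequence of distinct $(\ell,E)$-resonant sites with $|k_{i+1}-k_i|\le2\ell$ has fewer than $\ell^\kappa$ terms.
\end{lemma}

\begin{proof}
Suppose that there is such a sequence with exactly $\ell^\kappa$ terms. Choose $\mu_i\in\spec K_\ell$ within $\ell^{-a}$ of $E-k_i\cdot\omega$, and call $m_i=\lfloor(E-k_i\cdot\omega)/2\rfloor$ the \emph{level} of $k_i$. Put $Q=4(2\ell+1)^n+1$. By min--max and comparison with $\e=0$,
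\begin{equation}\label{four}
\text{an interval of length $4$ contains fewer than $Q$ eigenvalues of }K_\ell.
\end{equation}
For $i\ne i'$ and large $\ell$ we have $|(k_i-k_{i'})\cdot\omega|\ge\gamma(2\ell^{\kappa+1})^{-n-1}>2\ell^{-a}$. So the $\mu_i$ are distinct. As $\mu_i\in[2m_i-1,2m_i+3]$, fewer than $Q$ sites have any given level.

Let $\eta=\ell^{-(n+3)^2}$, and call $m$ \emph{exceptional} if $\Delta_m>\eta$. Consider a block of $Q$ consecutive sites. Their levels span an interval $[m_-,m_+]$ of length $O(\ell^{n+1})$. We claim that this interval contains an exceptional integer. If not, Lemma \ref{shift} and \eqref{tele} give, for each site of the block, an eigenvalue $\mu_i'$ of $K_\ell$ with
\[
\big|\mu_i'-\big(E-k_i\cdot\omega+2(m_+-m_i)\big)\big|\preceq\ell^{-a}+\ell^{n+3}\eta=o(\ell^{-(n+1)^2}).
\]
The $Q$ numbers $E-k_i\cdot\omega+2(m_+-m_i)$ lie in $[2m_+,2m_++2)$. By the Diophantine condition they are at least $\gamma(2\ell Q)^{-n-1}\asymp\gamma\ell^{-(n+1)^2}$ apart. Thus the $\mu_i'$ are distinct, contrary to \eqref{four}. The claim follows.

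All the levels lie in an interval of length $O(\ell^{\kappa+1})$. By Assumption $\mathcal B$ it contains $O(\eta^{-2n-2}\ln\ell)$ exceptional integers. Take $\lfloor\ell^\kappa/Q\rfloor$ disjoint blocks. The first site of each has its level within $O(\ell^{n+1})$ of one of these integers. Hence
\[
\lfloor\ell^\kappa/Q\rfloor\preceq Q\,\ell^{n+1}\eta^{-2n-2}\ln\ell.
\]
By \eqref{exps} this says $\ell^\kappa\preceq\ell^{\kappa-1}\ln\ell$, which is false for large $\ell$.
\end{proof}

\subsection{The multiscale step}
The next estimate holds at all energies, with no further condition on $\omega$.

\begin{Proposition}\label{msa}
There is $\e_*(\gamma)>0$ such that the following holds for $\e<\e_*(\gamma)$, all integers $L\ge1$ and all $E\in\R$. If $k$ is not $(L,E)$-resonant and $u\in D(K)$, then
\begin{equation}\label{PL}
\|u(k)\|\le2L^a\|\one_{k+\Lambda_L}(K-E)u\|+L^{-b}\|u\|.
\end{equation}
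\end{Proposition}

\begin{proof}
By translation we may take $k=0$, so that $\|(K_L-E)^{-1}\|\le L^a$. It suffices to prove that
\begin{equation}\label{hom}
\|u(0)\|\le L^{-b}\quad\text{if }\|u\|=1\text{ and }\one_{\Lambda_L}(K-E)u=0.
\end{equation}
Indeed, \eqref{PL} follows by applying this to a multiple of $u-(K_L-E)^{-1}\one_{\Lambda_L}(K-E)u$.

Let $L_0=L_0(\gamma)$ be large, and put $\e_*=L_0^{-a-b}$. In \eqref{hom} we have $\|(K_L-E)\one_{\Lambda_L}u\|\le\e$, hence $\|u(0)\|\le\e L^a$. This settles the case $L\le L_0$. For $L>L_0$ we argue by induction, using \eqref{PL} at the smaller scale $\ell$, where
\[
\ell=\lceil L^{1/(2\kappa+4)}\rceil,\qquad R=\lfloor\sqrt L\rfloor\asymp\ell^{\kappa+2}.
\]
Put $u_i=\one_{\Lambda_{iR}}u$ and $x_i=\|u_i\|$ for $0\le i\le R$.

Join two $(\ell,E)$-resonant sites if their distance is at most $2\ell$. By a \emph{cluster} we mean the $\ell$-neighborhood of a connected component of this graph. Clusters are pairwise disjoint, and by Lemma \ref{chain} their diameters are $O(\ell^{\kappa+1})=o(R)$.

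Fix $0\le i<R$. Let $A$ be the union of $\Lambda_{iR}$ and the clusters that meet it. Let $B$ be the set of $k$ such that $k+\Lambda_\ell$ meets both $A$ and its complement. Each cluster is contained in $A$ or disjoint from $A$, so no site of $B$ is $(\ell,E)$-resonant. Moreover, $A$ and $B+\Lambda_\ell$ lie in $\Lambda_{iR+R/2}\subset\Lambda_L$. Since $\one_A(K-E)u=0$,
\[
(K_L-E)\one_Au=\e\one_{\Lambda_L}[P,\one_A]u,\qquad\text{so}\qquad x_i\le L^a\|[P,\one_A]u\|.
\]
The commutator has kernel $\hat P(k-k')(\one_A(k')-\one_A(k))$. For $k'\notin B$ this vanishes unless $|k-k'|>\ell$. For $k'\notin\Lambda_{(i+1)R}$ it vanishes unless $|k-k'|\ge R/2$. Assumption $\mathcal A$ and Young's inequality give
\[
\|[P,\one_A]u\|\preceq\|\one_Bu\|+\ell^{-r}x_{i+1}+R^{-r}.
\]
For $k\in B$, the vector
\[
\one_{k+\Lambda_\ell}(K-E)u_{i+1}=-\e\one_{k+\Lambda_\ell}P(u-u_{i+1})
\]
has norm $O(R^{-r})$. The induction hypothesis, applied to $u_{i+1}$, gives $\|u(k)\|\preceq\ell^aR^{-r}+\ell^{-b}x_{i+1}$. As $\#B\preceq L^n$, we conclude from \eqref{exps} that
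\[
x_i\preceq L^{a+n/2}\big(\ell^{-b}x_{i+1}+L^aR^{-r}\big)\preceq L^{-n/2}\big(x_{i+1}+L^{-b}\big).
\]
If $L_0$ is large, then $x_i\le\frac12x_{i+1}+\frac14L^{-b}$. Since $x_R\le1$, we get $\|u(0)\|=x_0\le2^{-R}+\frac12L^{-b}\le L^{-b}$.
\end{proof}

\subsection{Proof of Theorem \ref{A1}}\label{end1}
Fix $\e<\e_*(\gamma)$. By Lemma \ref{double} below, for almost every $\omega$ there is $k_0$ with the following property.
\begin{itemize}
\item[(NR)] If $|k|\ge k_0$, $|E|\le|k|^{4n+4}$ and $\ell=\lfloor|k|/3\rfloor$, then $0$ and $k$ are not both $(\ell,E)$-resonant.
\end{itemize}
Fix such an $\omega\in\DC(\gamma,n+1)$. In this subsection constants may depend on $k_0$.

\smallskip
\emph{Step 1: the spectrum is pure point.}
Let $\EE$ be the spectral measure of $K$, let $I$ be a compact interval, and let $|k|$ be large. For $k'\in\{0,k\}$, let $Z_{k'}$ be the set of $E\in I$ for which $k'$ is not $(\ell,E)$-resonant. By (NR), $I=Z_0\cup Z_k$. Split $Z_{k'}$ into $O_I(\ell^{a+b})$ disjoint Borel sets $Z$ of diameter at most $\ell^{-a-b}$. Using \eqref{PL} with some $E\in Z$, we get $\|\one_{k'}\EE(Z)\|\le3\ell^{-b}$. By orthogonality, $\|\one_{k'}\EE(Z_{k'})\|^2\le C_I\ell^{a-b}$. Therefore
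\[
\sup_t\|\one_ke^{-\ii tK}\EE(I)\one_0\|^2\le C_I|k|^{a-b},
\]
which is summable in $k$. Also $\one_{\Lambda_L}\EE(I)$ is compact for each $L$, because $T\one_{\Lambda_L}\EE(I)$ is bounded. It follows that every vector $\EE(I)\one_0u$ has a precompact orbit under $e^{-\ii tK}$. By the RAGE theorem it lies in the closed span of the eigenvectors. Letting $I$ increase to $\R$ and using translations, we see that $K$ has pure point spectrum.

\smallskip
\emph{Step 2: the eigenfunctions.}
Multiplication by $e^{\ii k\cdot\theta}$ shifts eigenvalues by $k\cdot\omega$, which is nonzero for $k\ne0$. Choose one eigenvalue in each class modulo $\omega\cdot\Z^n$, and an orthonormal basis of its eigenspace. This gives a countable family, $K\psi_j=\lambda_j\psi_j$, such that the functions $e^{\ii k\cdot\theta}\psi_j$ form an orthonormal basis. Multiply each $\psi_j$ by a character, and change $\lambda_j$ accordingly, so that $\|\hat\psi_j(k)\|$ is largest at $k=0$.

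If $|k|\ge\max\{k_0,|\lambda_j|^{1/(4n+4)}\}$, then (NR) and \eqref{PL} give
\[
\|\hat\psi_j(k)\|=\min\{\|\hat\psi_j(0)\|,\|\hat\psi_j(k)\|\}\preceq|k|^{-b}.
\]
Hence $\sum_k\la k\ra\|\hat\psi_j(k)\|\preceq\la\lambda_j\ra^{1/4}$. With the eigenvalue equation, this shows that $\psi_j\in C^1(\T^n;L^2)\cap C(\T^n;\HH^2)$ and
\begin{equation}\label{center}
\|(T-\lambda_j)\psi_j(\theta)\|\preceq\la\lambda_j\ra^{1/4}\qquad\text{for all }\theta.
\end{equation}
The continuous function $(\psi_i(\theta),\psi_j(\theta))$ has the Fourier coefficients of the constant $\delta_{ij}$. So the $\psi_j(\theta)$ are orthonormal for every $\theta$.

By \eqref{center} and $T\ge1$, the $\lambda_j$ are bounded below. Suppose that $q$ of them are at most $\lambda$. Summing over these indices and using the variational principle, we get
\[
q^2=1+3+\dots+(2q-1)\le\sum(T\psi_j(\theta),\psi_j(\theta))\preceq q\la\lambda\ra.
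\]
We may thus label them so that $\lambda_0\le\lambda_1\le\cdots$, and then $j+1\preceq\la\lambda_j\ra$. In particular
\begin{equation}\label{sum}
\sum_j\la\lambda_j\ra^{-3/2}<\infty.
\end{equation}

\emph{Step 3: completeness at every $\theta$.}
For $v\in\HH^2$, \eqref{center} gives
\[
|(v,\psi_j(\theta))|\preceq\la\lambda_j\ra^{-3/4}\|Tv\|.
\]
By \eqref{sum}, the function $\sum_j|(v,\psi_j(\theta))|^2$ is continuous. It is at most $\|v\|^2$ by Bessel's inequality, and its mean is $\|v\|^2$ by Parseval's identity for the basis $e^{\ii k\cdot\theta}\psi_j$. So it equals $\|v\|^2$ everywhere. As $\HH^2$ is dense, $(\psi_j(\theta))_{j\ge0}$ is an orthonormal basis of $L^2(\R)$ for every $\theta$.

Define a unitary $U(\theta)$ by $U(\theta)h_j=\psi_j(\theta)$, and let $H_\infty h_j=\lambda_jh_j$. Each function $e^{-\ii\lambda_jt}\psi_j(\theta+\omega t)$ solves the evolution equation. This proves \eqref{red}.

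\smallskip
\emph{Step 4: Sobolev bounds.}
Let $v=\sum v_jh_j$ be a finite sum and $0<\delta<1$. By \eqref{center}, \eqref{sum} and the Cauchy--Schwarz inequality,
\[
\|(U(\theta)^*TU(\theta)-H_\infty)v\|\le C\sum_j|v_j|\la\lambda_j\ra^{1/4}\le\delta\|H_\infty v\|+C_\delta\|v\|.
\]
By the Kato--Rellich theorem, $U(\theta)^*TU(\theta)$ and $H_\infty$ have the same domain, and their graph norms are equivalent uniformly in $\theta$. Since $\delta$ is arbitrary, min--max gives $\lambda_j/(2j+1)\to1$. Hence $D(H_\infty)=\HH^2$, and $U(\theta)^{\pm1}$ are uniformly bounded on $\HH^2$. Interpolation gives the same on $\HH^p$, $0\le p\le2$. Strong continuity of $U$ follows from $\psi_j\in C(\T^n;\HH^2)$. That of the inverse follows from
\[
U(\theta')^{-1}-U(\theta)^{-1}=U(\theta')^{-1}\big(U(\theta)-U(\theta')\big)U(\theta)^{-1}.
\]
This completes the proof. \qed

\subsection{Proof of Theorem \ref{A2}}\label{kam}
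For an operator family $X(\theta;\omega)$, Lipschitz in $\omega$ on the current parameter set, let
\[
\|X\|_s=\sum_ke^{s|k|_1}\Big(\sup_\omega\|\hat X(k)\|+{\rm Lip}_\omega\hat X(k)\Big),\qquad\|X\|_s^+=\|X\|_s+\|[T,X]\|_s.
\]
Both norms are submultiplicative. Let $\rho_0=3\rho/4$, $P_0=\e P$ and $\e_0=C\e\ge\|P_0\|_{\rho_0}$. Set
\[
\e_{\nu+1}=\e_\nu^{3/2},\quad\delta_\nu=\e_\nu^{1/10},\quad\rho_{\nu+1}=\rho_\nu-\frac\rho{8(\nu+1)^2},\quad N_\nu=\frac{|\ln\e_\nu|}{\rho_\nu-\rho_{\nu+1}}.
\]
Then $\rho_\nu>\rho/2$, and for small $\e$
\begin{equation}\label{Nnu}
N_\nu\preceq|\ln\e_\nu|\,(\ln|\ln\e_\nu|)^2.
\end{equation}
Fix $\tau\in(n,\beta)$, and put $\gamma=\e_0^{1/20}$, $\Pi_0=\DC(\gamma,\tau)$ and $H_0=T$.

At step $\nu$ we have, on a set $\Pi_\nu$, a self-adjoint operator $K^\nu+P_\nu$, where
\[
K^\nu=-\ii\omega\cdot\partial_\theta+H_\nu,\qquad H_\nu=\diag(\lambda_j^\nu(\omega)),
\]
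with $\|H_\nu-T\|_0\le\sum_{\nu'<\nu}\e_{\nu'}$ and $\|P_\nu\|_{\rho_\nu}\le\e_\nu$. Let $\Pi_{\nu+1}$ consist of those $\omega\in\Pi_\nu$ for which
\begin{equation}\label{mel}
|k\cdot\omega+\lambda_i^\nu-\lambda_j^\nu|\ge\delta_\nu\qquad\text{for all }i,j\ge0,\ 0<|k|_1\le N_\nu.
\end{equation}
Let $Z$ be the diagonal part of $\hat P_\nu(0)$, and let $P_\nu'$ be the part of $P_\nu$ with $|k|_1\le N_\nu$. The equation $[K^\nu,X_\nu]=Z-P_\nu'$ has the skew-adjoint solution
\[
\hat X_\nu(k)_{ij}=-\frac{\hat P_\nu'(k)_{ij}}{k\cdot\omega+\lambda_i^\nu-\lambda_j^\nu},\qquad\hat X_\nu(0)_{jj}=0.
\]
The $\lambda_j^\nu$ are $1$-separated. So, on $\Pi_{\nu+1}$, the rows of the matrix of reciprocal divisors have $\ell^2$ norm $O(\delta_\nu^{-1})$, and the rows of its difference quotients in $\omega$ have $\ell^2$ norm $O(N_\nu\delta_\nu^{-2})$. Lemma \ref{schur} gives $\|X_\nu\|_{\rho_\nu}\preceq N_\nu\delta_\nu^{-2}\e_\nu$. The equation itself gives
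\[
[T,X_\nu]=Z-P_\nu'+\ii\omega\cdot\partial_\theta X_\nu-[H_\nu-T,X_\nu].
\]
Hence, for small $\e$,
\[
\|X_\nu\|^+_{\rho_\nu}\le CN_\nu^2\e_\nu^{4/5}\le\e_\nu^{3/4}.
\]
Now $e^{-X_\nu}(K^\nu+P_\nu)e^{X_\nu}=K^{\nu+1}+P_{\nu+1}$, where $H_{\nu+1}=H_\nu+Z$ and
\[
P_{\nu+1}=P_\nu-P_\nu'+\int_0^1e^{-tX_\nu}\big[(1-t)(Z-P_\nu')+P_\nu,X_\nu\big]e^{tX_\nu}dt.
\]
Thus $\|P_{\nu+1}\|_{\rho_{\nu+1}}\le\e_\nu^2+C\e_\nu^{7/4}\le\e_{\nu+1}$, and the iteration continues.

The products $U_\nu=e^{X_0}\cdots e^{X_{\nu-1}}$ are unitary for real $\theta$, and on $\Pi_\nu$ they satisfy
\begin{equation}\label{Unu}
\|U_\nu^{\pm1}-{\rm Id}\|^+_{\rho/2}\preceq\e^{3/4},\qquad KU_\nu h_j=\lambda_j^\nu U_\nu h_j+U_\nu P_\nu h_j.
\end{equation}
On $\Pi_\e=\bigcap_\nu\Pi_\nu$ they converge in $\|\cdot\|^+_{\rho/2}$ to a family $U$. This norm controls the operator norms on $L^2$ and $\HH^2$, hence on $\HH^p$ for $0\le p\le2$. Also $\lambda_j^\nu\to\lambda_j=2j+1+O(\e)$. In the limit $KUh_j=\lambda_jUh_j$, which gives \eqref{red}. The measure bound in \eqref{close} is Lemma \ref{meas2}. \qed

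\section{Measure estimates}\label{S6}

\begin{lemma}\label{double}
Under Assumption $\mathcal A$, for each $\e\le1$, almost every $\omega\in\Pi$ satisfies {\rm(NR)} for some $k_0$.
\end{lemma}

\begin{proof}
Let $|k|\ge9$ and $\ell=\lfloor|k|/3\rfloor$. Denote by $\mu_1(\omega)\le\mu_2(\omega)\le\cdots$ the eigenvalues of $K_\ell$. By min--max they are $(\ell+1)$-Lipschitz in each coordinate of $\omega$. If $0$ and $k$ are both $(\ell,E)$-resonant and $|E|\le|k|^{4n+4}$, then
\begin{equation}\label{dbl}
|k\cdot\omega+\mu_i(\omega)-\mu_{i'}(\omega)|<2\ell^{-a}
\end{equation}
for two eigenvalues of size $O(|k|^{4n+4})$. Comparison with $\e=0$ shows that $i,i'\preceq|k|^{5n+4}$.

Choose a coordinate $s$ with $|k_s|=|k|$. As a function of $\omega_s$, the expression inside the absolute value in \eqref{dbl} is monotone, with difference quotients of modulus at least $|k|-2\ell-2\ge1$. So \eqref{dbl} defines a set of measure $O(|k|^{-a})$. The union over $i,i'$ has measure $O(|k|^{10n+8-a})$. This is summable over $k$ because $a>11n+8$, and the Borel--Cantelli lemma applies.
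\end{proof}

We return to the notation of Sect.~\ref{kam}, with $\e$ small.

\begin{lemma}\label{gaps}
For $\omega\in\Pi_\nu$, $j\ge0$ and $d\ge1$,
\[
|\lambda_{j+d}^\nu-\lambda_j^\nu-2d|\le8\e\Delta_{j,d}+4\e_\nu.
\]
\end{lemma}

\begin{proof}
Regard $\psi_j=U_\nu h_j$ as a unit vector in $L^2(\R)\otimes L^2(\T^n)$. We have $(T-2j-1)\psi_j=[T,U_\nu]h_j$. So \eqref{Unu} gives
\[
\|\psi_j-h_j\|\le\tfrac14,\qquad\|w_j\psi_j\|\le2,\qquad\|(K-\lambda_j^\nu)\psi_j\|\le\e_\nu.
\]
Apply the identity $KS^d-S^d(K+2d)=\e[P,S^d]$ to $\psi_j$, and take the scalar product with $\psi_{j+d}$. This yields
\[
|\lambda_{j+d}^\nu-\lambda_j^\nu-2d|\,|(S^d\psi_j,\psi_{j+d})|\le4\e\Delta_{j,d}+2\e_\nu.
\]
Finally, $|(S^d\psi_j,\psi_{j+d})|\ge\frac12$.
\end{proof}

\begin{lemma}\label{meas2}
$\Meas(\Pi\setminus\bigcap_\nu\Pi_\nu)\preceq\e^{1/20}$.
\end{lemma}

\begin{proof}
Suppose that \eqref{mel} fails at $\omega\in\Pi_\nu$. Changing the sign of $k$ if necessary, we have $i=j+d$ with $0\le d\preceq N_\nu$. The Diophantine condition and \eqref{Nnu} give
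\[
|k\cdot\omega+2d|\ge\gamma N_\nu^{-\tau}\ge2(\delta_\nu+4\e_\nu).
\]
So $d\ge1$. Since $\gamma>16\e$, Lemma \ref{gaps} gives
\begin{equation}\label{big}
\Delta_{j,d}>N_\nu^{-\tau}.
\end{equation}
This condition does not involve $\omega$. We count the pairs $(j,d)$ that satisfy it.

By Assumption $\mathcal C$, either $j<e^d$ or $\LL(j)\preceq N_\nu^{\tau/\beta}$. In both cases $j+d\le J_\nu$, where $\ln J_\nu=\exp(CN_\nu^{\tau/\beta})$. By \eqref{big} and \eqref{tele}, some $m\in[j,j+d)$ satisfies $\Delta_m>cN_\nu^{-\tau-1}$. By Assumption $\mathcal B$, the number of possible triples $(k,j,d)$ is therefore at most
\[
N_\nu^C\exp(CN_\nu^{\tau/\beta})\le\e_\nu^{-1/20}.
\]
The last inequality follows from \eqref{Nnu} and $\tau<\beta$.

The $\lambda_j^\nu$ have Lipschitz constants $O(\e)$ and $k\ne0$, so each triple removes a set of measure $O(\delta_\nu)$. Thus $\Meas(\Pi_\nu\setminus\Pi_{\nu+1})\preceq\e_\nu^{1/20}$. It remains to sum over $\nu$ and to add $\Meas(\Pi\setminus\Pi_0)\preceq\gamma$.
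\end{proof}

\section{Appendix}

\begin{lemma}\label{schur}
If $A$ is bounded on $\ell^2$ and $\sum_j|B_{ij}|^2\le M^2$ for all $i$, then the matrix $(B_{ij}A_{ij})$ has operator norm at most $M\|A\|$.
\end{lemma}

\begin{proof}
By the Cauchy--Schwarz inequality,
\[
\sum_i\Big|\sum_jB_{ij}A_{ij}v_j\Big|^2\le M^2\sum_j|v_j|^2\sum_i|A_{ij}|^2\le M^2\|A\|^2\|v\|^2.\qedhere
\]
\end{proof}

\begin{lemma}\label{pert}
Let $I\subset\Z$, let $(e_i)$ be the standard basis of $\ell^2(I)$, and let $W$ be self-adjoint with $\|W\|\le M$. For real $\sigma$ with $|\sigma|\le1/(4M)$ and $i\in I$, the operator $\diag(2j)+\sigma W$ has an eigenvalue
\[
\mu_i(\sigma)=2i+\sigma W_{ii}+O(\sigma^2)
\]
which is $M$-Lipschitz in $\sigma$. It has an eigenvector $e_i+y$ with $\sum_j\la j-i\ra^2|y_j|^2=O(\sigma^2)$. The constants depend only on $M$.
\end{lemma}

\begin{proof}
By the Neumann series, the Riesz projection for the circle $|z-2i|=1$ is within $\frac43M|\sigma|\le\frac13$ of the projection onto $e_i$. Its range is therefore spanned by a vector $e_i+y$ with $y_i=0$ and $\|y\|=O(\sigma)$. The eigenvalue equation reads
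\[
\mu_i=2i+\sigma W_{ii}+\sigma(Wy)_i,\qquad(2j-\mu_i)y_j=-\sigma(W(e_i+y))_j\quad(j\ne i),
\]
and gives both estimates. The Lipschitz bound holds because a self-adjoint perturbation moves the spectrum by at most its norm.
\end{proof}

\end{document}
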